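\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\sub}{\underline S}
\newcommand{\super}{\overline S}
\numberwithin{equation}{section}

\title{Symmetry and monotonicity without positivity for elliptic and parabolic equations on nonsmooth domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet problem for
\[
u_t=\Delta u+f(t,u,\nabla u)
\]
on a bounded Lipschitz domain in $\R^N$, $N\ge2$, which is symmetric and convex in $x_1$. The function $f$ is measurable in $t$, Lipschitz in the other variables, and even in $u_{x_1}$. We prove that every bounded nonnegative ancient solution is even in $x_1$, and that at each time it is either zero, or positive and strictly decreasing in $x_1>0$. No positivity of the solution and no sign of $f(t,0,0)$ is assumed. For spatially homogeneous equations on such domains, this solves the problem of F\"oldes and Pol\'a\v cik on the symmetry of entire solutions. It follows that all bounded nonnegative solutions are asymptotically symmetric and monotone, even under an arbitrary decaying perturbation. For steady states, it follows that the Gidas--Ni--Nirenberg theorem holds for nonnegative solutions on all these domains. If the domain is convex or of class $C^1$, we obtain the same conclusions for a class of fully nonlinear equations that contains all autonomous, homogeneous, reflection invariant, uniformly parabolic equations with a Lipschitz nonlinearity.
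\end{abstract}

\section{Introduction}

This paper is about nonnegative solutions of the problem
\begin{equation}\label{eq}
u_t=F(t,x,u,\nabla u,\nabla^2u)\quad\text{in }\Om,\qquad u=0\quad\text{on }\partial\Om,
\end{equation}
and of its perturbation
\begin{equation}\label{eqh}
u_t=F(t,x,u,\nabla u,\nabla^2u)+h(x,t)\quad\text{in }\Om,\qquad u=0\quad\text{on }\partial\Om .
\end{equation}
The bounded domain $\Om\subset\R^N$ is convex in $x_1$ and symmetric about $H_0=\{x_1=0\}$. The equation in \eqref{eq} is invariant under all reflections in hyperplanes parallel to $H_0$. The function $h$ has no symmetry, but it tends to zero as $t\to\infty$. Our principal example is
\begin{equation}\label{model}
u_t=\Delta u+f(t,u,\nabla u).
\end{equation}
We ask whether the positivity hypotheses in the symmetry theorems for these problems can be dropped.

We first recall what is known about steady states. The positive ones are even in $x_1$ and decreasing in $x_1>0$, by the theorems of Gidas, Ni and Nirenberg \cite{GNN} and Berestycki and Nirenberg \cite{BN}. For nonnegative steady states, Pol\'a\v cik \cite{P3} proved the evenness under stronger regularity assumptions. Monotonicity can fail, because there may be zeros inside $\Om$. The standard example is $1+\cos x$ on $(-3\pi,3\pi)$, and examples with $N=2$ and $x$-dependent equations are given in \cite{P3,PT}. For the homogeneous equation $\Delta u+f(u)=0$ with $N\ge2$, interior zeros of nonzero solutions were excluded in balls by Castro and Shivaji \cite{CS}, and in $C^2$ domains by Pol\'a\v cik \cite{P2}, who used Serrin's theorem on overdetermined problems. Related results are in \cite{DPR,F2,HP}. In the plane, \cite{P4} covers domains that are piecewise $C^{1,1}$, or strictly convex in $x_1$, or convex in $x_2$. The analogous question in half-spaces was recently answered in \cite{QWW}. We know of no earlier result that covers all symmetric convex domains when $N\ge3$.

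In the parabolic case, the symmetry of entire solutions was proved by Babin \cite{Ba} and Babin and Sell \cite{BS} under a uniform positivity assumption. Asymptotic symmetry as $t\to\infty$ was proved in \cite{Ba,BS,F1,HP,P1}, using a positivity condition on the solution, a sign condition on the nonlinearity, or further geometric hypotheses. F\"oldes and Pol\'a\v cik \cite{FP} proved asymptotic symmetry without positivity for asymptotically autonomous semilinear equations. They also showed that a nonsymmetric bounded entire solution of the autonomous equation would have to emanate from an equilibrium with a nontrivial nodal set. They left open whether all bounded nonnegative entire solutions are symmetric.

We prove that for \eqref{model}, with $N\ge2$ and $\Om$ Lipschitz, no positivity hypothesis is needed. Every bounded nonnegative ancient solution is symmetric and monotone, whatever the time dependence of $f$ and the sign of $f(t,0,0)$. The elliptic theorem and the asymptotic symmetry theorem are consequences. We also treat $x$-dependent semilinear equations with $|f(t,x,0,0)|$ bounded away from zero and of one sign, and fully nonlinear equations on convex or $C^1$ domains. Rotational invariance is never assumed, so Serrin's theorem is not available.

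Here is the idea of the proof. If the moving hyperplane stops at a position $\la>0$, then a limit of the solution is symmetric on the union $D$ of a cap and its mirror image. As in \cite{P2,P3}, the reflected boundary is then a nodal set. We examine the points where $\bar D$ meets $\partial\Om$. There the solution behaves like a solution of the obstacle problem, and we use two ideas from that theory: quadratic nondegeneracy \cite{Ca} and the classification of global solutions in a half-space \cite{SU}. They show that $D$ coincides with $\Om$ near every contact point that is flat in a suitable sense. Flatness then propagates along a line parallel to the $x_1$-axis and never stops, which is absurd. On the other hand, Dahlberg's theorem on harmonic measure forces a flat point to exist. This last step is where we need $N\ge2$.

Ancient solutions that tend to zero as $t\to-\infty$ have to be renormalized, as in \cite[Section 4.1]{FP}. For nonautonomous equations the renormalized source terms may be unbounded and oscillatory. We deal with this by normalizing in $L^1$ and averaging in time.

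The paper does not settle the problem of \cite{FP} in all of its generality. Non-Lipschitz domains, the case $N=1$, and general $x$-dependent nonlinearities are not covered. In the last two cases the monotonicity assertion is false.

Section \ref{main} contains the statements, and Section \ref{prelim} collects standard estimates and two geometric lemmas. In Section \ref{caps} we show that symmetric caps do not occur. The two theorems are proved in Sections \ref{proof1} and \ref{proof2}.

\section{Main results}\label{main}

We write $x=(x_1,x')$ and set
\begin{gather*}
H_\la=\{x_1=\la\},\qquad \Om_\la=\{x\in\Om:x_1>\la\},\qquad \ell=\sup_{x\in\Om}x_1,\\
P_\la x=(2\la-x_1,x'),\qquad V_\la z(x)=z(P_\la x)-z(x)\quad(x\in\Om_\la,\ \la\ge0).
\end{gather*}
The nonlinearity $F(t,x,u,p,q)$ is a Borel function of $t\in\R$, $x\in\bar\Om$, $u\ge0$, $p\in\R^N$, and a symmetric matrix $q$. Put
\[
F_0(t,x)=F(t,x,0,0,0).
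\]
We call $F_0$ \emph{definite} if $F_0\equiv0$, or $\inf F_0>0$, or $\sup F_0<0$. We call $F$ \emph{semilinear} if $F=\operatorname{tr}q+f(t,x,u,p)$. Our hypotheses are as follows.

\begin{itemize}
\item[(D)] $N\ge2$, and $\Om$ is a bounded Lipschitz domain, convex in $x_1$ and symmetric about $H_0$.
\item[(F1)] (\emph{Regularity and ellipticity}) There is $\beta\ge1$ such that
\[
F(t,x,u,p,q)-F(t,x,\tilde u,\tilde p,\tilde q)\le \cM^+(q-\tilde q)+\beta|p-\tilde p|+\beta|u-\tilde u|
\]
for all values of the arguments. Here $\cM^\pm$ are the Pucci operators with ellipticity constants $1/\beta$ and $\beta$. The function $F_0$ is bounded, and it is continuous in $x\in\bar\Om$ uniformly in $t$.
\item[(F2)] (\emph{Symmetry}) $F$ does not depend on $x_1$, and
\[
F(t,x,u,P_0p,P_0qP_0)=F(t,x,u,p,q).
\]
\item[(F3)] (\emph{Structure}) One of the following holds:
\begin{itemize}
\item[(a)] $F$ is semilinear and independent of $x$;
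\item[(b)] $F$ is semilinear and $F_0$ is definite;
\item[(c)] $F$ is independent of $x$, $F_0$ is definite, and $\Om$ is convex or of class $C^1$.
\end{itemize}
\item[(H)] $h$ is bounded and measurable, and $\|h(\cdot,t)\|_{L^\infty(\Om)}\to0$ as $t\to\infty$.
\end{itemize}

A solution on a time interval $I$ is a nonnegative function in $C(\bar\Om\times I)\cap W^{2,1}_{N+1,\mathrm{loc}}(\Om\times I)$ that vanishes on $\partial\Om\times I$ and satisfies the equation almost everywhere. It is \emph{ancient} if $I=(-\infty,T)$ with $T\le\infty$.

\begin{theorem}\label{thm1}
Assume (D) and (F1)--(F3), and let $U$ be a bounded ancient solution of \eqref{eq}. Then, for each $t<T$,
\[
U(-x_1,x',t)=U(x_1,x',t)\qquad(x\in\Om).
\]
Moreover, either $U\equiv0$ on $\Om\times(-\infty,t]$, or $U(\cdot,t)$ is positive in $\Om$ and strictly decreasing in $x_1$ on $\Om_0$.
\end{theorem}

If $u$ is a bounded solution of \eqref{eqh} on $(0,\infty)$, then $\{u(\cdot,t):t\ge1\}$ is precompact in $C(\bar\Om)$ by H\"older estimates. Hence $u(\cdot,t)$ approaches the set $\omega(u)$ of its uniform limits along sequences $t_k\to\infty$.

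\begin{theorem}\label{thm2}
Assume (D), (F1)--(F3), and (H), and let $u$ be a bounded solution of \eqref{eqh} on $(0,\infty)$. Then every $z\in\omega(u)\setminus\{0\}$ is positive in $\Om$, even in $x_1$, and strictly decreasing in $x_1$ on $\Om_0$.
\end{theorem}

A constant $F_0$ is always definite. Theorem \ref{thm1} therefore contains the following elliptic result.

\begin{corollary}\label{cor}
Assume (D). Let $u\in C(\bar\Om)\cap W^{2,N+1}_{\mathrm{loc}}(\Om)$ be nonnegative, not identically zero, and zero on $\partial\Om$. Suppose that one of the following holds, with a nonlinearity satisfying (F1) and (F2):
\begin{itemize}
\item[(i)] $\Delta u+f(u,\nabla u)=0$;
\item[(ii)] $\Delta u+f(x,u,\nabla u)=0$, and $f(\cdot,0,0)$ has no zero in $\bar\Om$;
\item[(iii)] $F(u,\nabla u,\nabla^2u)=0$, and $\Om$ is convex or of class $C^1$.
\end{itemize}
Then $u$ is positive in $\Om$, even in $x_1$, and strictly decreasing in $x_1$ on $\Om_0$.
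\end{corollary}

\begin{remark}
(a) Since the solutions are bounded, truncation allows nonlinearities $f(t,u)$ that are only locally Lipschitz in $u$, uniformly in $t$. In particular, Corollary \ref{cor} applies to $\Delta u+f(u)=0$ for every locally Lipschitz $f$.

(b) Under our hypotheses, only alternative (i) of \cite[Theorem 2.3]{FP} occurs. We do not need the assumption of \cite{FP} that each $\Om_\la$ has finitely many components.

(c) The example $1+\cos x$ shows that $N\ge2$ is necessary. In (F3)(b), it is not enough that $F_0<0$ in the open set $\Om$. Indeed, on the rectangle $(-3\pi,3\pi)\times(0,\pi)$, the function $(1+\cos x_1)\sin x_2$ solves the Dirichlet problem for $\Delta u+2u-\sin x_2=0$ and has interior zeros; compare \cite{P3}.
\end{remark}

\section{Linear estimates and reflections}\label{prelim}

We assume (D) from now on. We write $d(x)=\operatorname{dist}(x,\partial\Om)$ and $Q_r=Q_r(x,t)=B(x,r)\times(t-r^2,t]$. Functions vanishing on $\partial\Om$ are extended by zero. The letters $c$, $C$ denote positive constants that may change from line to line.

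\subsection{Lipschitz domains}

We use the following known facts, in which $X\in\partial\Om$, $r$ is small, and $\ep\in(0,1)$.

\begin{itemize}
\item[(L1)] $\Om$ is the interior of $\bar\Om$, and $\partial\Om$ has a tangent plane at almost every point with respect to surface measure. Also $|B(X,r)\setminus\Om|\ge cr^N$ and $|\Om\cap B(X,r)\cap\{d<\ep r\}|\le C\ep r^N$. If $r_k\to0$, a subsequence of $(\Om-X)/r_k$ converges to the epigraph of a Lipschitz function.
\item[(L2)] Any two points of $\Om\cap B(X,2r)$ with $d\ge\ep r$ are joined by a chain of at most $C(1+|\log\ep|)$ overlapping balls $B(x_j,d(x_j)/4)\subset\Om\cap B(X,Cr)$ with $d(x_j)\ge c\ep r$ \cite{JK}.
\item[(L3)] There is $\alpha\in(0,1)$ such that the Green potential $\psi$ of $d^{\alpha-2}$ satisfies $\psi\le Cd^\alpha$ \cite{An}. Thus $\psi\ge0$ and $-\Delta\psi=d^{\alpha-2}$ in $\Om$. We fix this $\alpha$.
\item[(L4)] The harmonic measures $\omega^z$, $z\in\Om$, are absolutely continuous with respect to surface measure \cite{Da}.
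\end{itemize}

\subsection{Linear parabolic inequalities}

For $b\in\R$, let $\sub(b)$ and $\super(b)$ be the classes of continuous functions satisfying, in the viscosity sense,
\begin{align*}
w_t&\le \cM^+(\nabla^2w)+\beta|\nabla w|+\beta|w|+b,\\
w_t&\ge \cM^-(\nabla^2w)-\beta|\nabla w|-\beta|w|+b,
\end{align*}
respectively. For $b\ge0$, put $S(b)=\sub(b)\cap\super(-b)$ and $S=S(0)$. These classes contain the strong solutions of the same inequalities and are closed under locally uniform limits. The following estimates are standard \cite{CKS,Li,Wa}. The radii are bounded by $\operatorname{diam}\Om$, but may be arbitrary if the lower order terms are absent.

\begin{itemize}
\item[(P1)] If $w\in\sub(b)$, $b\ge0$, then $\sup_{Q_{r/2}}w\le C\big(\fint_{Q_r}w^++br^2\big)$.
\item[(P2)] Functions in $S(b)$ satisfy H\"older estimates in the interior, and up to a Lipschitz lateral boundary on which they vanish. Nonnegative ones satisfy the Harnack inequality. In both cases the additive error is $Cbr^2$. The strong maximum principle holds for nonnegative functions in $\super(0)$.
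\item[(P3)] If $0\le w\in S(b)$ in $B(x,\rho)\times(t-r^2,t+r^2]$, where $r/2\le\rho\le r$, then the Harnack inequality and Hopf's barrier give
\[
w(y,t+r^2)\ge c_0\,(1-|y-x|/\rho)\,w(x,t)-Cbr^2\qquad(y\in B(x,\rho)),
\]
with $c_0\in(0,1)$ independent of $w$, $\rho$, $r$.
\item[(P4)] Let $w\in S(b)$ in $Q_r$, and let $w(\cdot+z,\cdot)-w\in S$ for all $z$ in a subspace. Then $w$ is Lipschitz in those directions on $Q_{r/2}$, with constant $C(r^{-1}\sup_{Q_r}|w|+br)$. The same holds in a half-cylinder, for tangential directions, if $w$ vanishes on the flat side. This is the iteration of H\"older estimates in \cite[Section 5.3]{CC}.
\item[(P5)] Let $w\in S$, without lower order terms, in $\{x\cdot e>0\}\times(-\infty,0]$. If $w=0$ for $x\cdot e=0$ and $|w|\le C(1+|x|)$, then $w$ is a constant multiple of $x\cdot e$. This is Krylov's boundary $C^{1,\gamma}$ estimate in $Q_R$, with $R\to\infty$.
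\end{itemize}

Let $O\subset\Om$ be open. Let $w\in\sub(0)$ in $O\times(-\infty,0]$ be bounded, continuous up to the boundary, and nonpositive on $\partial O$. Extended by zero, $w^+$ belongs to $\sub(0)$ in $\R^N\times(-\infty,0]$. By comparison and (P1), the function $\nu(t)=\|w^+(\cdot,t)\|_\infty$ satisfies
\begin{equation}\label{nu}
\nu(t)\le e^{\beta(t-\tau)}\nu(\tau)\quad(\tau\le t),\qquad
\nu(t)\le C_0\int_{t-1}^t\!\int_O w^+ ,
\end{equation}
with $C_0$ independent of $O$. In particular, $\nu(t)\le C_0e^\beta|O|\,\nu(t-1)$. Since $\nu$ is bounded, we obtain the maximum principle for small domains (compare \cite{BN,P1}):
\begin{equation}\label{small}
w\le0\quad\text{if }C_0e^\beta|O|<1 .
\end{equation}

\subsection{From the equation to inequalities}

Fix one of the cases in (F3). A bounded nonnegative function $U\in C(\bar\Om\times(-\infty,0])$ that vanishes on $\partial\Om$ is called \emph{admissible} if the following holds for some function $F_0(t,x)$ with the properties required in (F1)--(F3).

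\begin{itemize}
\item[(A1)] $U\in\sub(\sup F_0)\cap\super(\inf F_0)$. For each $\la\in[0,\ell)$, the functions $V_\la U$ and $V_\la(U\circ P_0)$ belong to $S$ in $\Om_\la\times(-\infty,0]$.
\item[(A2)] In cases (a) and (c), $U(\cdot+z,\cdot)-U\in S$ wherever it is defined, for each $z\in\R^N$.
\item[(A3)] In cases (a) and (b), $U\in W^{2,1}_{p,\mathrm{loc}}$ for all $p<\infty$, and
\[
|U_t-\Delta U-F_0|\le\beta(U+|\nabla U|).
\]
\end{itemize}

By (F1), (F2), and interior $L^p$ estimates, a bounded ancient solution of \eqref{eq} is admissible, once any given time $t<T$ has been shifted to $0$. We shall prove the conclusions of Theorem \ref{thm1} for all admissible functions.

\subsection{Doubled caps and flat points}\label{geometry}

Fix $\la\in(0,\ell)$ and a component $G$ of $\Om_\la$. Write $\Om=\{|x_1|<\zeta(x')\}$ with $\zeta\ge0$ lower semicontinuous. The projection $G'$ of $G$ to the $x'$-space is a component of $\{\zeta>\la\}$. The \emph{doubled cap}
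\[
D=\{x:\ x'\in G',\ |x_1-\la|<\zeta(x')-\la\}
\]
is the component of $\Om\cap P_\la\Om$ that contains $G$. Since $D\ne\Om$, the set $\Om\cap\partial D$ is nonempty. Since $\partial D\subset\partial\Om\cup P_\la\partial\Om$, every $z\in C(\bar\Om)$ that vanishes on $\partial\Om$ has the following property:
\begin{equation}\label{zero}
V_\la z\equiv0\text{ in }G\quad\Longrightarrow\quad z=0\text{ on }\partial D.
\end{equation}
The slices $D_\sigma=\{x':(\sigma,x')\in D\}$ satisfy
\begin{equation}\label{slices}
D_{\sigma'}\subset D_\sigma,\qquad [\sigma-2\la,\sigma]\times D_\sigma\subset\Om\qquad(\sigma'\le\sigma\le\la).
\end{equation}
Define the contact set
\[
\Sigma=\bar D\cap\partial\Om\cap\{x_1\le\la\}.
\]
It contains $\{\la\}\times\partial G'$, which is nonempty because $N\ge2$.

A point $X\in\Sigma$ is called \emph{flat} if there is a unit vector $e$ such that, for each $\ep\in(0,1)$ and all small $r$,
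\[
\Gamma_\ep\cap B(X,r)\subset\Om,\qquad D\cap B(X,r)\subset\Gamma_{-\ep},
\]
where $\Gamma_{\pm\ep}=\{x:(x-X)\cdot e>\pm\ep|x-X|\}$. Thus, asymptotically, a half-space lies between $D$ and $\Om$. Every point of $\Sigma$ at which $\partial\Om$ has a tangent plane is flat.

\begin{lemma}\label{slide}
If there is a flat point, then there is a flat point in the closure of $\Om\setminus\bar D$.
\end{lemma}

\begin{proof}
Suppose that no flat point lies in that closure, and let $X=(s,y)$ be flat. Near $X$ we have $\Om\subset\bar D\subset P_\la\bar\Om$. By (L1), it follows that $\Om\subset P_\la\Om$ near $X$, and hence that $\Om=D$ near $X$.

By \eqref{slices}, the slices $D_\sigma$ with $\sigma\le\la$ close to $s$ then agree near $y$. Using also the symmetry of $D$ if $s=\la$, we see that near $X$ the set $D=\Om$ is a cylinder parallel to the $x_1$-axis. Therefore $e$ is unique and orthogonal to that axis. All points $(\sigma,y)$ with $\sigma\le\la$ close to $s$ are flat, with the same $e$.

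Let $s_*<s$ be the least number such that $(s_*,s]\times\{y\}$ consists of flat points. It is finite, and $X_*=(s_*,y)\in\Sigma$. Choose $\sigma\in(s_*,s]$ with $\sigma<s_*+\la$. By \eqref{slices},
\[
D\subset\R\times D_\sigma\subset\Om\qquad\text{near }X_*.
\]
The previous paragraph, applied at $(\sigma,y)$, shows that $\R\times D_\sigma$ has a tangent half-space at every point of $\R\times\{y\}$. So $X_*$ is flat. But then the points just below $X_*$ are flat as well, contrary to the choice of $s_*$.
\end{proof}

\begin{lemma}\label{nt}
Let $X$ be flat. If both $D$ and $\Om\setminus\bar D$ have positive upper Lebesgue density at $X$, then there are points $x_k\in\Om\cap\partial D$ with $x_k\to X$ and $d(x_k)\ge c|x_k-X|$.
\end{lemma}

\begin{proof}
For some $\ep>0$, the set $D$ meets the convex cone $\Gamma_\ep$ arbitrarily close to $X$. If $\partial D$ does so too, we are done. Otherwise $\Gamma_\ep\subset D$ near $X$. By (L1), there are $z_k\in\Om\setminus\bar D$ with $z_k\to X$ and $d(z_k)\ge c|z_k-X|$. The chain in (L2) that joins $z_k$ to $X+|z_k-X|e\in D$ meets $\partial D$ at a point with the required properties.
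\end{proof}

\section{Nonexistence of symmetric caps}\label{caps}

We keep the notation of Subsection \ref{geometry}. For a unit vector $e$, we write $\Pi=\{x:x\cdot e>0\}$.

\subsection{An elliptic inequality}

The following proposition will be applied to time averages of solutions of semilinear equations. The term $W/d$ accounts for the gradient dependence of $f$.

\begin{proposition}\label{ell}
Let $a\in C(\bar\Om)$ be positive on $\bar\Om$. Let $W\in W^{2,p}_{\mathrm{loc}}(\Om)$ for all $p<\infty$, and suppose that, for some $K$,
\begin{equation}\label{W}
0\le W\le Kd^\alpha,\qquad |\Delta W-a|\le K\,(d^\alpha+W/d)\qquad\text{in }\Om.
\end{equation}
Then $V_\la W\not\equiv0$ in $G$.
\end{proposition}

In this subsection we assume, for a contradiction, that $V_\la W\equiv0$ in $G$. By \eqref{zero}, $W=0$ on $\partial D$. We can write $\Delta W=\kappa W+g$ with $|\kappa|\le K/d$ and $g$ bounded. Hence the Harnack inequality holds in the form
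\begin{equation}\label{harn}
\sup_{B(x,d(x)/4)}W\le C\Big(\inf_{B(x,d(x)/4)}W+d(x)^2\Big).
\end{equation}

\begin{lemma}\label{piece}
Let $E$ be one of the sets $\Om$, $D$, $\Om\setminus\bar D$, and let $v=W\chi_E$. For $X\in\partial\Om$, put $M(r)=\sup_{B(X,r)}v$. There is $\gamma<1$ such that, for every $p>0$ and all small $r$, uniformly in $X$,
\begin{gather}
M(r)\le C_p\Big(\fint_{B(X,2r)}v^p\Big)^{1/p}+CrM(2r),\label{lmp}\\
M(r)\le\gamma M(2r).\label{hold}
\end{gather}
If $X\in\bar E$, then $M(r)\ge cr^2$, and $E$ has positive upper density at $X$.
\end{lemma}

\begin{proof}
Near $\partial\Om$ we have $\Delta W\ge a_*-KW/d$ for some $a_*>0$. Let $B=B(x,\rho)$ be a small ball whose center $x\in\bar\Om$ is close to $\partial\Om$. There is a continuous function $\phi$ on $\bar B$ with
\[
0\le\phi\le C\rho,\qquad -\Delta\phi\ge1/d\quad\text{in }B\cap\Om.
\]
Indeed, take $\phi=(3\rho)^{1-\alpha}\psi$ if $d(x)\le2\rho$, and $\phi=(\rho^2-|\cdot-x|^2)/(2N\rho)$ otherwise. With $M=\sup_Bv$, we obtain
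\begin{equation}\label{corr}
\Delta(v-KM\phi)\ge a_*\qquad\text{in }E\cap B.
\end{equation}
So $(v-KM\phi)^+$ is subharmonic in $B$, vanishes outside $\Om$, and differs from $v$ by at most $C\rho M$. Take $B=B(X,2r)$. The local maximum principle for subharmonic functions gives \eqref{lmp}. The weak Harnack inequality and the exterior density bound in (L1) give \eqref{hold}.

Next let $v(x)>0$, and put $\ep=a_*/(8N)$. We claim that $M>\ep\rho^2$ for all $\rho$ below a threshold independent of $x$. Suppose that $M\le\ep\rho^2$, and let $z\in E\cap B(x,\rho/2)$. By \eqref{corr}, the function
\[
v-KM\phi-\frac{a_*}{2N}|\cdot-z|^2
\]
is subharmonic in $E\cap B$. It is nonpositive on the boundary of this set, so $v(z)\le C\rho M\le M/4$. Thus the supposition also holds with $\rho/2$ in place of $\rho$. Iteration gives $v(x)=0$, which proves the claim.

Near $\partial\Om$, the function $W$ cannot vanish on an open set. So a point $X\in\bar E\cap\partial\Om$ is a limit of points where $v>0$, and $M(r)\ge cr^2$ follows. If $E$ had density zero at $X$, then \eqref{lmp} would give $M(r)\le M(2r)/8$ for small $r$. This implies $M(r)=O(r^3)$, a contradiction.
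\end{proof}

The next lemma is a special case of the classification of Shahgholian and Uraltseva \cite{SU}. A short proof is given in the Appendix.

\begin{lemma}\label{liou}
Let $v\in C(\R^N)$ vanish outside $\Pi$ and satisfy $0\le v\le C|x|^2$. Assume that $\Delta v$ is bounded in $\Pi$, that $\Delta v=a_0>0$ in $\{v>0\}$, and that $0\in\operatorname{supp}v$. Then $v=\frac{a_0}2(x\cdot e)^2$ in $\Pi$.
\end{lemma}

\begin{lemma}\label{noflat}
There are no flat points.
\end{lemma}

\begin{proof}
Otherwise, Lemma \ref{slide} gives a flat point $X$ in the closure of $\Om\setminus\bar D$. By Lemmas \ref{piece} and \ref{nt}, there are zeros $x_k\in\Om$ of $W$ with $r_k:=|x_k-X|\to0$ and $d(x_k)\ge cr_k$.

We first show that
\begin{equation}\label{quad}
W(x)\le C|x-X|^2 .
\end{equation}
Let $\theta=c_0/4$ and $\varphi(r)=r^{-2}W(X+re)$. For small $r$, the ball $B(X+re,(1-\theta/2)r)$ lies in $\Om$, and $d\ge\theta r/4$ on it. Hence $r^2|\kappa|\le1$ there. After rescaling this ball to unit size, (P3) gives
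\[
\varphi(\theta r)\ge2\varphi(r)-C_1
\]
for all small $r$. If $\varphi(r)>C_1$ for one such $r$, then $\varphi(\theta^jr)\to\infty$. But \eqref{harn}, (L2), and $W(x_k)=0$ show that $\varphi$ is bounded on the intervals $[\theta r_k,r_k]$, uniformly in $k$. Therefore $\varphi(r)\le C_1$ for all small $r$.

By \eqref{harn} and (L2), there is now $m>0$ such that $W\le Cr^2(r/d)^m$ in $\Om\cap B(X,2r)$. Apply \eqref{lmp} with $E=\Om$ and $p=1/(2m)$. By (L1), we get $M(r)\le Cr^2+CrM(2r)$. This implies \eqref{quad}.

Now consider the functions $W(X+r_kx)/r_k^2$. They are locally bounded by \eqref{quad}, and locally equicontinuous by interior estimates and \eqref{hold}. Along a subsequence, they converge locally uniformly to a function $W_\infty$, and $(\Om-X)/r_k$ converges to a Lipschitz epigraph $\Om^\infty\supset\Pi$. By \eqref{W},
\[
\Delta W_\infty=a(X)\ \text{ in }\Om^\infty,\qquad W_\infty=0\ \text{ on }\partial\Om^\infty .
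\]
We may also assume that $(x_k-X)/r_k\to x_\infty\in\Om^\infty$. Then $W_\infty(x_\infty)=0$.

Along a further subsequence, the same rescalings of $W\chi_D$ converge to a function $v_\infty$. It vanishes outside $\Pi$ by flatness, and it equals $W_\infty$ where it is positive. Lemma \ref{piece} gives $0\in\operatorname{supp}v_\infty$. Since $W$ and $\nabla W$ vanish on $\Om\cap\partial D$, we have
\begin{equation}\label{cut}
W\chi_D\in W^{2,p}_{\mathrm{loc}}(\Om),\qquad \Delta(W\chi_D)=\chi_D\Delta W\quad\text{in }\Om.
\end{equation}
So $\Delta v_\infty$ is bounded in $\Pi$. By Lemma \ref{liou},
\[
W_\infty=v_\infty=\tfrac12a(X)(x\cdot e)^2\qquad\text{in }\Pi.
\]
By analyticity, this formula for $W_\infty$ holds in all of the connected set $\Om^\infty$. The boundary condition gives $\partial\Om^\infty\subset\partial\Pi$. As $\Om^\infty$ is a Lipschitz epigraph, it equals $\Pi$. Then $W_\infty(x_\infty)>0$, a contradiction.
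\end{proof}

\begin{proof}[Proof of Proposition \ref{ell}]
We shall find a flat point, contrary to Lemma \ref{noflat}. By that lemma and (L1), $\Sigma$ has surface measure zero.

Let $v=W\chi_D$ and $\Phi=\chi_D\Delta W$. By \eqref{W}, $|\Phi|\le Cd^{\alpha-1}$, so $\Phi\in L^1(\Om)$. By \eqref{cut} and (L3), $v$ is the Green potential of $-\Phi$. If $\mathcal G$ is the Green function of $\Om$ and $\phi\in C_c^\infty(\R^N)$, then
\[
\int_\Om\mathcal G(x,z)\Delta\phi(x)\,dx=-\phi(z)+\int_{\partial\Om}\phi\,d\omega^z .
\]
Consequently, in the sense of distributions on $\R^N$,
\[
\Delta v=\Phi+\mu,\qquad \mu=-\int_\Om\Phi(z)\,\omega^z\,dz .
\]
The finite signed measure $\mu$ is supported in $\bar D\cap\partial\Om$. By (L4), its restriction to $\{x_1\le\la\}$ is zero. Moreover, $\mu$ is the singular part of $\Delta v$, and $v=v\circ P_\la$. So $\mu$ is invariant under $P_\la$, and therefore $\mu=0$.

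Suppose that $v\le Cd^\sigma$ for some $\sigma\in(0,1]$. Then $|\Phi|\le Cd^{\sigma-1}$. For $Y\in\partial\Om$ we have $v(Y)=0$, so Green's formula and (L1) give
\[
\fint_{B(Y,2r)}v\le C\int_0^{2r}\rho^{1-N}\int_{B(Y,\rho)}|\Phi|\,dx\,d\rho\le Cr^{1+\sigma}.
\]
By \eqref{lmp}, $v\le Cd^{1+\sigma}$. Taking first $\sigma=\alpha$ and then $\sigma=1$, we obtain $v\le Cd^2$. Hence $\Delta v$ is bounded on $\R^N$, and $|\Delta v-a|\le Cd^\alpha$ in $D$.

Since $N\ge2$, we can choose a unit vector $e=(0,e')$. Let $y\in\partial G'$ minimize $x'\cdot e'$ over the closure of $G'$. Then $X=(\la,y)\in\Sigma$ and $D\subset X+\Pi$. The functions $v(X+rx)/r^2$ are precompact in $C_{\mathrm{loc}}(\R^N)$ as $r\to0$. By Lemmas \ref{piece} and \ref{liou}, each of their limits equals $\frac12a(X)(x\cdot e)^2$ in $\Pi$. Therefore, for every $\ep>0$, we have $v>0$ in $\Gamma_\ep$ near $X$. In particular, $\Gamma_\ep\subset\Om$ near $X$. Thus $X$ is flat.
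\end{proof}

\subsection{The fully nonlinear case}

Time averaging is not available for fully nonlinear equations, and we argue directly in space and time.

\begin{proposition}\label{fully}
Let $\Om$ be convex or of class $C^1$. Let $Z\in C(\bar\Om\times(-\infty,0])$ be bounded, nonnegative, and zero on $\partial\Om$. Assume that $Z\in\sub(-\delta)\cap\super(-K)$ for some $\delta,K>0$, and that $Z(\cdot+z,\cdot)-Z\in S$ for all $z\in\R^N$. Then $V_\la Z\not\equiv0$ in $G\times(-\infty,0]$.
\end{proposition}

\begin{proof}
Suppose not. Then $Z=0$ on $\partial D\times(-\infty,0]$.

\emph{Step 1: nondegeneracy.} Let $E$ be $\Om$, $D$, or $\Om\setminus\bar D$, and let $X\in\bar E\cap\partial\Om$. Put
\[
M_E(r)=\sup\{Z(x,t):x\in E\cap B(X,r),\ t\le-2\}.
\]
Let $\bar x\in E$ and $r\le1$. For a small fixed $\ep>0$, the function $\ep(|x-\bar x|^2-2-t)$ satisfies, in $Q_r(\bar x,-2)$, the strict reverse of the inequality that defines $\sub(-\delta)$. It does not exceed $Z$ at $(\bar x,-2)$. Hence it cannot be strictly larger than $Z$ on the whole parabolic boundary of $Q_r(\bar x,-2)\cap(E\times\R)$. Since $Z=0$ on $\partial E$, the supremum of $Z$ over this set is at least $\ep r^2$. Letting $\bar x\to X$, we get
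\begin{equation}\label{nd}
M_E(r)\ge cr^2 .
\end{equation}
The function $Z\chi_E$ belongs to $\sub(0)$ in $\R^N\times(-\infty,0]$. So (P1) gives
\[
M_E(r)\le Cr^{-N}|E\cap B(X,2r)|\,M_E(2r).
\]
As in Lemma \ref{piece}, $E$ has positive upper density at $X$.

\emph{Step 2: there are no flat points.} Otherwise, Lemmas \ref{slide} and \ref{nt} give a flat point $X$ and points $x_k\in\Om$ with $r_k=|x_k-X|\to0$, $d(x_k)\ge cr_k$, and $Z(x_k,\cdot)\equiv0$. Since $\Om$ is convex or $C^1$, its tangent cone at $X$ is exactly $\Pi$.

Let $\theta=c_0/4$ and $\varphi(r,t)=r^{-2}Z(X+re,t)$. By (P3),
\[
\varphi(\theta r,t+r^2)\ge2\varphi(r,t)-C_1
\]
for small $r$ and $t\le-1/2$. By the Harnack inequality, $\varphi$ is bounded on $[\theta r_k,r_k]\times(-\infty,-1/2]$, uniformly in large $k$. As before, it follows that $\varphi(r,t)\le C_1$ for small $r$ and all $t\le-1$.

Given $\ep>0$, the Harnack inequality now yields $Z\le C_\ep r^2$ for small $r$, $t\le-2$, and $x\in B(X,2r)$ with $(x-X)\cdot e>\ep r$. The remaining part of $\Om\cap B(X,2r)$ has measure at most $C\ep r^N$. Applying (P1) to $(Z-C_\ep r^2)^+$, we obtain
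\[
M_\Om(r)\le C_\ep'r^2+C\ep M_\Om(2r).
\]
With $C\ep=1/8$, this gives $M_\Om(r)\le Cr^2$.

By (P2), a subsequence of $r_k^{-2}Z(X+r_kx,-2+r_k^2t)$ converges locally uniformly on $\R^N\times(-\infty,0]$. The limit $Z_\infty$ vanishes outside $\Pi$ and satisfies $0\le Z_\infty\le C|x|^2$. In $\Pi$, it and its differences satisfy the assumed inequalities without the terms of order one and zero. Also $Z_\infty(x_\infty,\cdot)\equiv0$ for some $x_\infty\in\Pi$.

Let $z\perp e$. By (P4), $Z_\infty(\cdot+z,\cdot)-Z_\infty$ grows at most linearly. By (P5), it equals $k\,x\cdot e$ for a constant $k$. Then
\[
0\le Z_\infty(x+jz,t)=Z_\infty(x,t)+jk\,x\cdot e\qquad(j\in\mathbb Z),
\]
so $k=0$. Thus $Z_\infty$ depends only on $x\cdot e$ and $t$. It is bounded in the slab $0<x\cdot e<x_\infty\cdot e$ and vanishes on both faces. In the absence of lower order terms, the barrier argument of Step 1 applies to this slab for every $r>0$. It shows that $Z_\infty$ is unbounded there, a contradiction.

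\emph{Step 3: there is a flat point.} If $\Om$ is $C^1$, every point of $\Sigma$ is flat. Let $\Om$ be convex. Choose $X=(\la,y)\in\Sigma$ at which $\Om\cap H_\la$ has a unique supporting half-space within $H_\la$. Let $(n_1,n')$ be the outer normal of a supporting hyperplane of $\Om$ at $X$. Since $(0,y)\in\bar\Om$, we have $n_1\ge0$. Since $\la<\ell$, we have $n'\ne0$. It suffices to exclude $n_1>0$, for then the supporting hyperplane is unique and $X$ is flat.

Suppose that $n_1>0$. Put $\xi=-n'\cdot(x'-y)/|n'|$ and $L=|n'|/n_1$. Then $D$ lies in the wedge $|x_1-\la|<L\xi$. On this wedge, define
\[
\Psi=\xi^\ep\Big(\xi-\frac{(x_1-\la)^2}{2L^2\xi}\Big),\qquad\text{so that}\quad \tfrac12\xi^{1+\ep}\le\Psi\le\xi^{1+\ep}.
\]
For $\ep=0$, $\Psi$ is concave and $\cM^+(\nabla^2\Psi)\le-c/\xi$. By homogeneity and continuity, $\cM^+(\nabla^2\Psi)\le-c\,\xi^{\ep-1}$ for some $\ep>0$. Hence
\[
\cM^+(\nabla^2\Psi)+\beta|\nabla\Psi|+\beta\Psi\le0\qquad(\xi<\xi_0)
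\]
if $\xi_0$ is small. We also require that $L\xi_0<\la$, and that \eqref{small} apply to subsets of $D\cap\{\xi<\xi_0\}$.

Barriers at supporting hyperplanes give $Z\le Cd$. By (P4), $Z$ is then Lipschitz in $x$, uniformly in $t$. For $\tau\in(0,\la)$, consider
\[
w(x,t)=Z(x,t)-Z(x_1-\tau,x',t)\quad\text{in }O=\{x\in D:x_1<\la+\tau/2,\ \xi<\xi_0\}.
\]
Then $w\in S$. On $\partial O$, we have $w\le0$ at points of $\partial D$, and $w=0$ where $x_1=\la+\tau/2$, by symmetry. Where $\xi=\xi_0$, we have $w\le C\tau$. Applying \eqref{small} to $w-C\tau\Psi$ with $C$ large, we get $w\le C\tau\xi^{1+\ep}$ in $O$.

Given $x\in D$ with $x_1\le\la$ and $\xi<\xi_0$, choose $\tau\le L\xi$ such that $(x_1-\tau,x')\in\partial D$. This gives $Z(x,t)\le C\xi^{2+\ep}$. By symmetry, $M_D(r)\le Cr^{2+\ep}$, contrary to \eqref{nd}.

Steps 2 and 3 contradict each other, and the proposition is proved.
\end{proof}

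\section{Proof of Theorem \ref{thm1}}\label{proof1}

In this section $U$ is an admissible function, and
\[
n(t)=\int_{t-1}^t\!\int_\Om U\,dx\,ds\qquad(t\le0).
\]

\subsection{Renormalized translates}

We first show that $U$ cannot be almost symmetric on a cap, relative to its own size.

\begin{lemma}\label{comp}
Let $\la\in(0,\ell)$, and let $G$ be a component of $\Om_\la$. Let $s_k\le0$, let $(m_k)$ be a bounded sequence of positive numbers, and set
\[
u_k(x,t)=U(x,s_k+t)/m_k,\qquad n_k(t)=n(s_k+t)/m_k\qquad(t\le0).
\]
Assume that $n_k(t)\le Ce^{-At}$ for some $A>0$, and that $V_\la u_k\to0$ locally uniformly in $G\times(-\infty,0)$. Then $n_k(t)\to0$ for every $t<0$.
\end{lemma}

\begin{proof}
It suffices to obtain the conclusion along a subsequence of any given subsequence. Fix $x_0\in\Om\cap\partial D$.

\emph{Step 1: definite $F_0$.} Consider cases (b) and (c). If $F_0\equiv0$, then $u_k\in S$, and $\|u_k(\cdot,t)\|_\infty\le C_0n_k(t)$ by \eqref{nu}. If $F_0\not\equiv0$, then $\inf n>0$. Otherwise, by (P2), translates of $U$ would converge uniformly to zero on $\bar\Om\times[-1,0]$, which is incompatible with (A1). Since $n_k(0)\le C$, the numbers $m_k$ are then bounded away from zero.

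In either case, (P2) shows that a subsequence of $u_k$ converges locally uniformly on $\bar\Om\times(-\infty,0]$. Its limit $Z$ satisfies $V_\la Z\equiv0$ in $G$, so $Z(x_0,\cdot)\equiv0$. If $F_0\ge0$, the strong maximum principle gives $Z\equiv0$, and we are done. If $\sup F_0<0$, then case (c) is ruled out by Proposition \ref{fully}.

There remain case (a), and case (b) with $\sup F_0<0$. In case (a), the source terms $F_0/m_k$ need not be bounded.

\emph{Step 2: a gradient estimate.} We claim that, uniformly in $k$,
\begin{equation}\label{grad}
|\nabla u_k(x,t)|\le C\Big(\frac1r\fint_{Q_r(x,t)}u_k+r\Big)\qquad(r\le d(x)/2).
\end{equation}
In case (b) the source terms are uniformly bounded, and \eqref{grad} follows from (P1) and interior $L^p$ estimates.

In case (a), (A2) shows that the spatial derivatives of $u_k$ belong to $S$. They therefore satisfy the interior H\"older estimate, with some exponent $\gamma>0$. Compare $\nabla u_k(y,s)$ with a smooth weighted average of $\nabla u_k$ over $Q_{\theta\rho}(y,s)$, and integrate by parts in that average. For $\theta\in(0,1/2)$, this gives
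\[
|\nabla u_k(y,s)|\le C\theta^\gamma\sup_{Q_\rho(y,s)}|\nabla u_k|+C_\theta\,\rho^{-N-3}\int_{Q_\rho(y,s)}u_k .
\]
Let $\rho$ be half the parabolic distance from $(y,s)\in Q_r(x,t)$ to the parabolic boundary of $Q_r(x,t)$. Multiply by $\rho^{N+3}$ and take the supremum over $(y,s)$. For small $\theta$, the first term on the right is absorbed, and \eqref{grad} follows.

\emph{Step 3: bounds for time averages.} For $T\le0$, let $\eta(t)=(T-t)^+e^{(A+1)t}$, and define
\begin{gather*}
W_k^T=\int\eta\,u_k\,dt,\qquad Y_k^T=\int_{-\infty}^Te^{(A+1)t}u_k\,dt,\\
a_k^T(x)=-\frac1{m_k}\int\eta(t)F_0(s_k+t,x)\,dt .
\end{gather*}
The functions $W_k^T$ and $Y_k^T$ are nonnegative and bounded in $L^1(\Om)$. The contributions of $t<-R$ to their $L^1$ norms tend to zero as $R\to\infty$, uniformly in $k$.

For $0\le\tau\le r^2$ we have $\eta(t)\le C\eta(t-\tau)$. Therefore \eqref{grad} gives
\begin{equation}\label{avgrad}
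|\nabla W_k^T(x)|\le\int\eta\,|\nabla u_k(x,t)|\,dt\le C\Big(\frac1r\fint_{B(x,r)}W_k^T+r\Big)\qquad(r\le d(x)/2).
\end{equation}
So $W_k^T$ and $\nabla W_k^T$ are locally bounded in $\Om$, uniformly in $k$ and $T$. Multiply the inequality in (A3) by $\eta$ and integrate by parts in $t$. Using \eqref{avgrad}, we obtain
\begin{equation}\label{av}
|\Delta W_k^T-a_k^T-Y_k^T|(x)\le C\Big(\frac1r\sup_{B(x,r)}W_k^T+r\Big)\qquad(r\le d(x)/2).
\end{equation}
In case (a), the $a_k^T$ are constants. Testing \eqref{av} with a fixed bump function shows that they are bounded, uniformly in $k$ and $T$. In case (b), for fixed $T$, they are equicontinuous and lie between two positive constants.

Let $M_k=\max W_k^T$. Since $Y_k^T\ge0$, we have $\Delta W_k^T\ge-C(1+M_k)/d$. The maximum principle in $\{d<\sigma\}$ gives, on that set,
\[
W_k^T\le C_\sigma+C(1+M_k)\sigma^{1-\alpha}\psi\le C_\sigma+C\sigma(1+M_k),
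\]
where $C_\sigma$ bounds $W_k^T$ on $\{d\ge\sigma\}$. For small $\sigma$, this shows that $M_k\le C$. A second comparison with $\psi$, now in all of $\Om$, yields
\[
W_k^T\le Cd^\alpha .
\]

\emph{Step 4: the limit of the averages.} Fix $T<0$. Along a subsequence, $W_k^T\to W$, $W_k^0\to W^0$, and $a_k^T\to a$, uniformly on $\bar\Om$. By the hypothesis and the bound on the tails, $V_\la W=V_\la W^0=0$ in $G$. Since $Y_k^T\le W_k^0/|T|$, \eqref{av} shows that $W\in W^{2,p}_{\mathrm{loc}}(\Om)$ for all $p<\infty$, and
\begin{equation}\label{lim}
|\Delta W-a|(x)\le C\Big(W^0(x)+\frac1r\sup_{B(x,r)}W+r\Big)\qquad(r\le d(x)/2).
\end{equation}
For $\rho\le d(x)/4$, the Harnack inequality for the Poisson equation in $B(x,2\rho)$ then gives
\[
\sup_{B(x,\rho)}W\le C\Big(W(x)+\rho^2+\rho\sup_{B(x,3\rho)}W\Big).
\]
Apply this with $\rho=d(x)/4$ and then with $\rho=d(x)/12$. As $W$ is bounded, we get
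\[
\sup_{B(x,d(x)/12)}W\le C\big(W(x)+d(x)^2\big).
\]
Inserting this in \eqref{lim}, we see that $W$ satisfies \eqref{W}.

By Proposition \ref{ell}, $a$ cannot be positive on $\bar\Om$. This rules out case (b). In case (a), it shows that the constant $a$ is nonpositive. Now $W(x_0)=W^0(x_0)=0$ and $\nabla W(x_0)=0$. With $r=|x-x_0|$, the right side of \eqref{lim} tends to zero as $x\to x_0$. If $a<0$, then $W$ would be strictly superharmonic near its minimum point $x_0$. Hence $a=0$.

\emph{Step 5: conclusion in case (a).} Step 4 applies to every subsequence. So $a_k^T\to0$ for every $T<0$, and the convergence is bounded. Put $c_k(t)=F_0(s_k+t)/m_k$. Since
\[
\partial_T^2a_k^T=-e^{(A+1)T}c_k(T),
\]
we have $c_k\to0$ in the sense of distributions on $(-\infty,0)$.

The relation $W^0(x_0)=0$ shows that $u_k(x_0,\cdot)\to0$ in $L^1_{\mathrm{loc}}(-\infty,0)$. The gradients $\nabla u_k$ are locally bounded by \eqref{grad}, and locally equicontinuous because their components belong to $S$. Along a subsequence, $u_k(x,t)-u_k(x_0,t)$ therefore converges locally uniformly, with its spatial gradient, to a function $u$. Then $u_k\to u$ in $L^1_{\mathrm{loc}}$, and
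\[
u\ge0,\qquad u(x_0,\cdot)\equiv0,\qquad |u_t-\Delta u|\le\beta(u+|\nabla u|)
\]
in $\Om\times(-\infty,0)$. The strong maximum principle gives $u\equiv0$. Thus $W^0\equiv0$, so $\int_\Om W_k^0\to0$. This implies $n_k(t)\to0$ for each $t<0$.
\end{proof}

\subsection{Moving the hyperplanes}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $\la\in[0,\ell)$, let $\nu_\la(t)=\|(V_\la U)^-(\cdot,t)\|_{L^\infty(\Om_\la)}$. Since $V_\la U\ge0$ on $\partial\Om_\la$, the estimates \eqref{nu} apply to $\nu_\la$. As $(V_\la U)^-\le U$, they give $\nu_\la\le C_0n$. By \eqref{small}, $\nu_\la\equiv0$ for $\la$ close to $\ell$. Set
\[
\la_*=\inf\{\la>0:\ \nu_\mu\equiv0\text{ for all }\mu\in[\la,\ell)\}.
\]
By continuity, $V_{\la_*}U\ge0$.

Suppose that $\la_*>0$. Then there are $\la_k\nearrow\la_*$ with $\nu_k:=\nu_{\la_k}\not\equiv0$. Fix a ball $B$ with $\bar B\subset\Om_{\la_*}$. By iterating the Harnack inequality, we find $A>0$ with the following property. If $w\in S$ is positive in $\Om_{\la_*}\times(1,\infty)$, then
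\begin{equation}\label{A}
e^{At}\int_{t-1}^t\!\int_Bw\to\infty\qquad(t\to\infty).
\end{equation}
Define
\[
m(t)=\max_{\tau\le t}e^{-A(t-\tau)}n(\tau).
\]
Let $\theta_k\in(0,C_0]$ be the least constant with $\nu_k\le\theta_km$ on $(-\infty,0]$. Choose $t_k\le0$ such that
\begin{equation}\label{tk}
\nu_k(t_k)>\tfrac12\theta_km(t_k).
\end{equation}
By \eqref{nu} and \eqref{tk},
\[
0<m(t_k)\le2e^{2\beta}m(t_k-2).
\]
Let the maximum that defines $m(t_k-2)$ be attained at $\tau_k\le t_k-2$. Then $n(\tau_k)>0$, and for all $t\le t_k$,
\begin{equation}\label{growth}
n(t)\le e^{A(t_k-t)}m(t_k)\le2e^{2\beta+2A}e^{-A(t-\tau_k)}n(\tau_k).
\end{equation}
Set $T_k=t_k-\tau_k$ and $u_k(x,t)=U(x,\tau_k+t)/n(\tau_k)$ for $t\le T_k$. We may assume that $T_k\to T_\infty\in[2,\infty]$.

The functions $V_{\la_*}u_k$ and $V_{\la_k}u_k$ belong to $S$. By \eqref{growth}, (P1), and (P2), they are locally bounded and equicontinuous in $\Om_{\la_*}$, up to the times $T_k$. So both converge along a subsequence. They have the same limit $w\ge0$. Indeed, for every test function $\phi$,
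\[
\iint(V_{\la_k}u_k-V_{\la_*}u_k)\,\phi=\iint u_k\,(\phi\circ P_{\la_k}-\phi\circ P_{\la_*})\to0
\]
by \eqref{growth}.

Apply Lemma \ref{comp} with $s_k=\tau_k+1$ and $m_k=n(\tau_k)$. In the notation of that lemma, $n_k(-1)=1$. Hence $w\not\equiv0$ in $G\times(-\infty,1)$ for every component $G$ of $\Om_{\la_*}$. By the strong maximum principle, $w>0$ in $\Om_{\la_*}$ for $t\ge1$.

If $T_\infty=\infty$, then \eqref{growth} contradicts \eqref{A}. So $T_\infty<\infty$. Given $\ep>0$, choose a compact set $\mathcal K\subset\Om_{\la_*}$ with $|\Om_{\la_k}\setminus\mathcal K|<\ep$ for large $k$. Since $w>0$ on $\mathcal K\times[1,T_\infty]$, we have $V_{\la_k}U>0$ on $\mathcal K\times[t_k-1,t_k]$ for large $k$. Now \eqref{nu}, the inequality $m(t_k-1)\le e^Am(t_k)$, and \eqref{tk} give
\[
\nu_k(t_k)\le C_0e^\beta\ep\,\nu_k(t_k-1)\le C_0e^{\beta+A}\ep\,\theta_km(t_k)\le2C_0e^{\beta+A}\ep\,\nu_k(t_k).
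\]
For small $\ep$ this is impossible, since $\nu_k(t_k)>0$. Thus $\la_*=0$.

We have shown that $V_\la U\ge0$ for all $\la\in[0,\ell)$. The same holds for the admissible function $U\circ P_0$. Taking $\la=0$ in both statements, we see that $U$ is even in $x_1$.

Finally, fix $t\le0$. Suppose that $V_\la U(x,t)=0$ for some $\la>0$ and $x\in\Om_\la$. By the strong maximum principle, $V_\la U\equiv0$ in $G\times(-\infty,t]$, where $G$ is the component containing $x$. Lemma \ref{comp}, with $s_k=t$ and $m_k=1$, gives $U\equiv0$ on $\Om\times(-\infty,t]$. Otherwise, $V_\la U(\cdot,t)>0$ in $\Om_\la$ for every $\la\in(0,\ell)$. Then $U(\cdot,t)$ is strictly decreasing in $x_1\ge0$. Being nonnegative and even, it is positive in $\Om$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{proof2}

Let $z\in\omega(u)$, and choose $t_k\to\infty$ with $u(\cdot,t_k)\to z$. By (P2), a subsequence of $u(\cdot,t_k+\cdot)$ converges locally uniformly on $\bar\Om\times(-\infty,0]$. The limit $U$ is bounded, nonnegative, and zero on $\partial\Om$, and $U(\cdot,0)=z$.

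On any time interval, $u$ satisfies the inequalities in (A1) and (A2) up to an additive error of at most twice the supremum of $|h|$ there. By (H), these errors disappear in the limit.

In the semilinear cases, interior $L^p$ estimates show that the translates also converge weakly in $W^{2,1}_{p,\mathrm{loc}}$, and that their gradients converge locally uniformly. A subsequence of $F_0(t_k+\cdot,\cdot)$ converges weakly$^*$ in $L^\infty$. Its limit has the same upper and lower bounds and the same modulus of continuity in $x$ as $F_0$. It is independent of $x_1$, and in case (a) it is independent of $x$. With this limit in place of $F_0$, the function $U$ satisfies (A3), and hence also the first condition in (A1).

Thus $U$ is admissible in all cases. The result of Section \ref{proof1}, at time $0$, gives the stated properties of $z$. \qed

\section{Appendix: Proof of Lemma \ref{liou}}

By estimates up to a flat boundary, the functions $v_R(x)=R^{-2}v(Rx)$, $R>0$, are bounded in $C^{1,1/2}_{\mathrm{loc}}(\bar\Pi)$. Fix a unit vector $z\perp e$, and let $w=(\partial_zv)^+$. Then $w\le C|x|$, and $w=0$ on $\partial\Pi$. Where $w>0$ we have $v>0$, so $w$ is harmonic there. Hence $w$ is subharmonic in $\Pi$. Comparison with harmonic functions in half-balls shows that
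\[
k:=\sup_{x\in\Pi}\frac{w(x)}{x\cdot e}<\infty .
\]

Suppose that $k>0$. Choose $R_j\to\infty$ such that $v_{R_j}\to v_\infty$ in $C^1_{\mathrm{loc}}(\bar\Pi)$. The functions
\[
k\,x\cdot e-(\partial_zv_{R_j})^+
\]
are nonnegative and superharmonic in $\Pi$. If their limit were positive at some point, Hopf's lemma would bound them below by $c\,x\cdot e$ in $\Pi\cap B(0,1)$, uniformly for large $j$. Rescaling would give $w\le(k-c)\,x\cdot e$ in all of $\Pi$, contrary to the definition of $k$. Therefore $\partial_zv_\infty=k\,x\cdot e$ in $\Pi$. This is impossible, because $v_\infty\ge0$.

So $k=0$ for every $z\perp e$, and $v=V(x\cdot e)$. On $(0,\infty)$ we have $V''=a_0\chi_{\{V>0\}}$, and the quadratic bound gives $V(0)=V'(0)=0$. Thus $V$ is convex and nondecreasing. Since $0\in\operatorname{supp}v$, it is positive on $(0,\infty)$. Hence $V(s)=a_0s^2/2$. \qed

\end{document}
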